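\documentclass[11pt]{amsart}
\usepackage[hmargin=32mm, vmargin=27mm, includefoot]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title[Lattices in triple products of Kac--Moody groups]{Irreducible lattices in triple products of maximal Kac--Moody groups are arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

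\begin{abstract}
Let $G_1$ be the maximal Kac--Moody group of Mathieu and Rousseau over a finite field, of any indecomposable non-spherical type. Let $\Gamma<G_1\times\dots\times G_n$ be a topologically irreducible lattice, the other factors being arbitrary second countable locally compact groups. We prove that if $n\geq 3$, then $G_1$ is of affine type. If moreover $\Gamma$ acts faithfully on the building of $G_1$ and the factors are compactly generated, then $\Gamma$ is $S$-arithmetic. The same holds for the geometric completion whenever the diagram has an affine subdiagram, in every characteristic. Caprace and Monod had treated simply laced and certain $3$-spherical types, with CAT(0) groups as the other factors. The proof rests on an extension theorem for linear representations of compact open subgroups.
\end{abstract}
\maketitle

\section{Introduction}

By Margulis' theorem~\cite{Margulis}, an irreducible lattice in a product of two or more isotropic simple algebraic groups over local fields is arithmetic. Kac--Moody theory shows that this fails for more general simple locally compact groups: over a large finite field, a minimal Kac--Moody group is a lattice with dense projections in the product of its two completions~\cite{Remy,CG}.

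Caprace and Monod discovered that a third factor restores rigidity. Their main theorem~\cite[Theorem~1.1]{CM12} asserts that a lattice with faithful projections in $G_1\times\dots\times G_n$ is arithmetic when $n\geq 3$, the $G_i$ are cocompact isometry groups of proper CAT(0) spaces, and $G_1$ is a complete Kac--Moody group of one of two kinds. Either its type is simply laced, or it is $3$-spherical and not Gromov hyperbolic and the characteristic is odd. These conditions provide an open parabolic subgroup whose Levi factor is an algebraic group of higher rank. We give an argument which needs neither such a subgroup nor any geometry on the other factors.

\medskip
Let $A$ be an indecomposable generalised Cartan matrix, not of finite type. Let $\cG_A$ be the simply connected minimal Kac--Moody group of type $A$ over a finite field $\FF_q$ of characteristic $p$. We write $\widehat G_A$ for the \textbf{maximal group} of Mathieu and Rousseau and $\overline G_A$ for the closure of $\cG_A$ in it. The two coincide if $p>|a_{ij}|$ for all $i\neq j$, see~\cite[6.11]{Rousseau}. By a \textbf{complete Kac--Moody group} of type $A$ we mean either $\widehat G_A$ or a quotient of $\overline G_A$ by a compact normal subgroup. This includes the \textbf{geometric completion} considered in~\cite{CM12}, which is the closure of the image of $\cG_A$ in the automorphism group of its building. All locally compact groups are assumed second countable.

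\begin{thm}\label{thm:main}
Let $G_1$ be a complete Kac--Moody group of type $A$ over $\FF_q$ satisfying one of the following conditions:
\begin{itemize}
\item[(a)] $G_1=\widehat G_A$;
\item[(b)] $G_1=\overline G_A$ and $q\geq 4$;
\item[(c)] $A$ has a principal submatrix of affine type.
\end{itemize}
Let $n\geq 3$ and let $G_2,\dots,G_n$ be any locally compact groups. Suppose that $\Gamma<G_1\times\dots\times G_n$ is a lattice whose projection to $G_1\times G_i$ is dense for each $i\geq 2$.

Then $A$ is of affine type. If in addition $\Gamma$ acts faithfully on the building of $G_1$ and each $G_i$ is compactly generated, then $\Gamma$ is $S$-arithmetic.
\end{thm}

Arithmeticity is defined in \S\,\ref{sec:set-up}. It implies that every $G_i$ has a cocompact normal subgroup which is a compact extension of a finite product of simple algebraic groups over local fields.

Case~(a) puts no restriction on the type or on the field. It covers for instance all groups of rank two and of compact hyperbolic type, whose proper parabolic subgroups are compact. Case~(c) applies to every completion. It contains all the types of~\cite{CM12}, by Lemma~4.1 there, and allows characteristic two as well as affine subdiagrams with only two vertices. The lattice is not assumed uniform or finitely generated. The density hypothesis holds when $\Gamma$ is \textbf{topologically irreducible}, that is, dense in every proper sub-product.

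\begin{cor}\label{cor:product}
Let $G_1,\dots,G_n$ be maximal Kac--Moody groups over finite fields, of arbitrary indecomposable non-spherical types, with $n\geq 3$. If their product has a topologically irreducible lattice $\Gamma$, then every $G_i$ is of affine type and $\Gamma$ is $S$-arithmetic modulo a finite normal subgroup.
\end{cor}

In case~(c), density can be traded for faithfulness, at the price of a finiteness condition on a single other factor. Call a totally disconnected locally compact group an \textbf{irreducible CAT(0) group} if it is a closed group of isometries of an unbounded irreducible proper CAT(0) space $X\neq\RR$, acting cocompactly, minimally and without fixed point at infinity. Geometric completions are examples~\cite[\S\,4.2]{CM12}.

\begin{thm}\label{thm:faithful}
Let $G_1$ be the geometric completion of type $A$ over $\FF_q$, where $A$ has a principal submatrix of affine type. Let $n\geq 3$ and let $G_2,\dots,G_n$ be non-compact, compactly generated, totally disconnected locally compact groups, $G_2$ being an irreducible CAT(0) group. Let $\Gamma<G_1\times\dots\times G_n$ be a lattice projecting faithfully to each factor.

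If $\Gamma$ is uniform or if $G_2$ has property~{\upshape(T)}, then $A$ is of affine type and $\Gamma$ is $S$-arithmetic in the product of the closures of its projections.
\end{thm}

\begin{remark}
Two cases are not settled here. The first is that of geometric completions without affine subdiagram. There one cannot hope to conclude that $A$ is affine, since some indefinite matrices of rank two have geometric completion $\mathrm{PSL}_2(\FF_q(\!(t)\!))$, see~\cite{Mar14,Mar19}. The second is that of lattices with faithful projections satisfying no density or finiteness condition. The theorem of~\cite{CM12} is stated in that generality for its types, and is thus not formally contained in ours; see Remark~\ref{rem:CM}.
\end{remark}

\begin{remark}
The geometric completion of adjoint type contains the simply connected one as an open subgroup of finite index. Passing to that subgroup preserves our hypotheses, so both theorems apply to adjoint groups upon replacing $\Gamma$ by a finite index subgroup.
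\end{remark}

Theorem~\ref{thm:main} is deduced from the following \textbf{local-to-global principle}, which is not specific to Kac--Moody groups.

\begin{thm}\label{thm:extension}
Let $\Gamma<G_1\times\dots\times G_n$ be a lattice in a product of $n\geq 3$ locally compact groups, with dense projection to $G_1\times G_i$ for each $i\geq 2$. Let $U<G_1$ be a compact open subgroup and $\HH$ an absolutely simple adjoint group over a non-Archimedean local field $k$.

Then every continuous homomorphism $U\to\HH(k)$ with Zariski-dense image extends to a continuous homomorphism $G_1\to\HH(k)$.
\end{thm}

It then suffices to find, in each indefinite type, a representation of a compact open subgroup which does not extend. We obtain one by lowering the entries of $A$ until the matrix becomes affine.

\medskip
The idea of intersecting $\Gamma$ with an open subgroup having a linear quotient comes from~\cite{CM12}. That linearity forces arithmeticity for lattices in products goes back to~\cite{Monod,BMZ,CM09b}. Our main tool is the superrigidity theorem of Bader and Furman~\cite{BF}. The homomorphisms obtained by lowering $A$ are due to Marquis~\cite{Mar19}, who applied them to the linearity problem for compact open subgroups. Section~\ref{sec:algebraic} follows the pattern of~\cite[\S\,5]{CM09b} and~\cite{BFS}. The passage from faithful to large projections in \S\,\ref{sec:faithful} is in the spirit of Caprace and Le~Boudec~\cite{CLB}.

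\section{Lattices with dense projections}

\subsection{Conventions}\label{sec:set-up}
Local fields are non-Archimedean. A \textbf{simple adjoint group} is a connected, absolutely simple algebraic group of adjoint type. If $\HH$ is such a group, isotropic over a local field $k$, then $\HH(k)^+$ denotes the image of the $k$-points of its simply connected cover $\widetilde\HH$. It is a closed, simple, normal subgroup of $\HH(k)$ with compact Abelian quotient~\cite[I.1.5.6, I.2.3.1]{Margulis}, and its proper open subgroups are compact~\cite[Theorem~(T)]{Prasad82}.

For a finite set $S$ of places of a global function field $K$, we write $\cO_S$ for the ring of $S$-integers, $\HH_S=\prod_{w\in S}\HH(K_w)$ and $\HH_S^+=\prod_{w\in S}\HH(K_w)^+$. A lattice $\Gamma<G_1\times\dots\times G_n$ is called \textbf{$S$-arithmetic} if there exist
\begin{itemize}
\item[---] a simple adjoint group $\HH$ over a global function field $K$,
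\item[---] a finite set $S=S_1\sqcup\dots\sqcup S_n$ of places at which $\HH$ is isotropic,
\item[---] proper continuous homomorphisms $\phi_i\colon G_i\to\HH_{S_i}$ with image containing $\HH^+_{S_i}$,
\end{itemize}
such that $\prod_i\phi_i$ maps $\Gamma$ injectively onto a subgroup of $\HH(K)$ commensurable with $\HH(\cO_S)$.

We denote by $\pr_i$ the projection to $G_i$. Recall that a lattice meets every open subgroup in a lattice, and is a lattice in every closed subgroup containing it.

\begin{thm}[{Bader--Furman~\cite[Theorem~1.2]{BF}}]\label{thm:BF}
Let $\Lambda<T_1\times\dots\times T_m$ be a lattice in a product of locally compact groups, with dense projection to each factor. Let $\HH$ be a simple adjoint group over a field $F$ which is complete for an absolute value. If $\rho\colon\Lambda\to\HH(F)$ has Zariski-dense unbounded image, then $\rho=\bar\rho\circ\pr_i$ for some $i$ and some continuous homomorphism $\bar\rho\colon T_i\to\HH(F)$.
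\end{thm}

\subsection{Zariski-dense subgroups}
We record some standard facts, in a form valid in all characteristics.

\begin{lem}\label{lem:Zariski}
Let $\HH$ be a simple adjoint group over a field $K$ and let $\Sigma<\HH(K)$ be Zariski-dense.
\begin{itemize}
\item[(i)] For any field $F\supseteq K$, the commensurator of $\Sigma$ in $\HH(F)$ lies in $\HH(K)$.
\item[(ii)] A subgroup of $\HH(K)$ is Zariski-dense if it is infinite and commensurated by $\Sigma$, or non-trivial and normalised by $\Sigma$.
\item[(iii)] If $K$ is a countable subfield of a local field, then $\Sigma$ is unbounded for some absolute value on $K$.
\item[(iv)] If $K$ is a local field and $\Sigma$ is unbounded, then $\Sigma$ normalises no non-trivial bounded subgroup of $\HH(K)$. If moreover $\Sigma$ contains an open subgroup of $\HH(K)^+$, then it contains $\HH(K)^+$.
\end{itemize}
\end{lem}

\begin{proof}
(i) If $g$ commensurates $\Sigma$, then conjugation by $g$ maps a Zariski-dense set of $K$-points to $K$-points, so it is defined over $K$. Thus $\mathrm{Ad}(g)$ is $K$-rational, and $\mathrm{Ad}$ is a closed immersion because $\HH$ is adjoint.

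(ii) The identity component of the Zariski closure is normal in $\HH$, and a finite subgroup normalised by $\Sigma$ is central.

(iii) Embed $\HH$ in $\GL_d$. Only finitely many roots of unity have degree at most $d$ over a given local field. If all eigenvalues of elements of $\Sigma$ were roots of unity, the characteristic polynomial would take finitely many values on $\Sigma$. It would then be constant on $\HH$, which is absurd. Let thus $\lambda$ be an eigenvalue of infinite order. The field generated by $\lambda$ has an absolute value with $|\lambda|\neq 1$, by Kronecker's theorem if $\lambda$ is an algebraic number and trivially if it is transcendental. Extend this absolute value to the countable field $K(\lambda)$ and restrict it to $K$.

(iv) Such a bounded subgroup is Zariski-dense by~(ii), so it fixes no point at infinity of the Bruhat--Tits building. Its fixed point set is therefore non-empty, bounded and $\Sigma$-invariant, a contradiction. Under the additional assumption, it follows that $\Sigma\cap\HH(K)^+$ is an unbounded open subgroup of $\HH(K)^+$.
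\end{proof}

\begin{lem}\label{lem:quotient}
Let $\sigma\colon U\to\GL_d(k_0)$ be a continuous representation of a topological group over a local field, and let $\Sigma<U$ be such that $\sigma(\Sigma)$ is not virtually soluble. Then there are an open subgroup $U'\supseteq\ker\sigma$ of finite index, a simple adjoint group $\HH$ over a finite extension $k$ of $k_0$, and a continuous homomorphism $U'\to\HH(k)$ with Zariski-dense image which is trivial on $\ker\sigma$ but not on $\Sigma\cap U'$.
\end{lem}

\begin{proof}
Let $\mathbf M$ be the identity component of the Zariski closure of $\sigma(U)$, and $U'$ its preimage. Over a finite extension, $\mathbf M$ maps with soluble kernel onto a product of simple adjoint groups. The image of $\Sigma\cap U'$ is non-trivial in one of them.
\end{proof}

\subsection{Representations of open subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
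Let $\pi\colon U\to\HH(k)$ be the given homomorphism and set
$$\Lambda=\Gamma\cap(U\times G_2\times\dots\times G_n).$$
This is a lattice in $U\times G_2\times\dots\times G_n$, commensurated by $\Gamma$. Since $U\times G_i$ is open in $G_1\times G_i$, the projections of $\Lambda$ to $U$ and to each $G_i$ with $i\geq 2$ are dense. In particular $\rho=\pi\circ\pr_1\colon\Lambda\to\HH(k)$ has Zariski-dense image.

As $\Lambda$ is countable, $\HH$ has a model over a countable subfield $K\subseteq k$ with $\rho(\Lambda)\subseteq\HH(K)$. By Lemma~\ref{lem:Zariski}(iii), there is a completion $F$ of $K$ such that $\rho(\Lambda)$ is unbounded in $\HH(F)$. By Theorem~\ref{thm:BF}, the map $\rho\colon\Lambda\to\HH(F)$ extends continuously to one of the factors. This factor cannot be the compact group $U$. Hence $\rho=\bar\rho\circ\pr_i$ for some $i\geq 2$ and some homomorphism $\bar\rho\colon G_i\to\HH(F)$.

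The formula $\tau=\bar\rho\circ\pr_i$ now defines an extension of $\rho$ to the whole of $\Gamma$. The group $\tau(\Gamma)$ commensurates $\rho(\Lambda)$, so it lies in $\HH(K)$ by Lemma~\ref{lem:Zariski}(i). We may therefore return to the original field and regard $\tau$ as a homomorphism $\Gamma\to\HH(k)$.

The kernel of $\pr_1|_\Gamma$ lies in $\Lambda$ and is killed by $\rho$. Thus $\tau$ descends to the dense subgroup $\pr_1(\Gamma)$ of $G_1$. It agrees with $\pi$ on $\pr_1(\Gamma)\cap U=\pr_1(\Lambda)$, hence is continuous. Since $\HH(k)$ is complete, $\tau$ extends continuously to $G_1$, and the extension agrees with $\pi$ on $U$ by density.
\end{proof}

\section{Lattices with an algebraic factor}\label{sec:algebraic}

The next statement is close to~\cite[Theorem~5.20]{CM09b}. That reference excludes some types in characteristics $2$ and $3$ and non-uniform lattices in rank one, all of which we need.

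\begin{prop}\label{prop:arith}
Let $\LL$ be an isotropic simple adjoint group over a local field $k$ of characteristic $p>0$, and let $G_1<\LL(k)$ be a closed subgroup containing $\LL(k)^+$. For $2\leq i\leq n$, let $G_i$ be a locally compact group which is either compactly generated or a closed subgroup of a compactly generated totally disconnected locally compact group. Let $\Gamma<G_1\times\dots\times G_n$ be a lattice projecting densely to each factor and faithfully to $G_1$.

Then $\Gamma$ is $S$-arithmetic, with $S_1$ a single place.
\end{prop}

We use the commensurator criterion for arithmeticity. \emph{Let $\Delta<\LL(k)$ be a lattice such that the closure of its commensurator contains $\LL(k)^+$. Then there are a global field $K$, a place $v$ with $K_v=k$ and a $K$-form $\HH$ of $\LL$ such that $\Delta$ is commensurable with $\HH(\cO_{\{v\}})$.} This is due to Margulis~\cite[IX.1.9, Theorem~(B)]{Margulis} for finitely generated lattices, and to Lifschitz~\cite{Lifschitz} in the remaining case of non-uniform lattices of rank one.

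\begin{proof}[Proof of Proposition~\ref{prop:arith}]
We identify $\Gamma$ with its Zariski-dense image in $\LL(k)$.

\smallskip
\emph{Step 1: each $G_i$ has a compact open subgroup.}
Choose open subgroups $O_i<G_i$ with $O_i/G_i^\circ$ compact. The lattice $\Sigma=\Gamma\cap\prod_i O_i$ of $\prod_i O_i$ is commensurated by $\Gamma$. Suppose that it is infinite. Choose a model of $\LL$ over a countable subfield $K_0\subseteq k$ with $\Gamma\subseteq\LL(K_0)$. By Lemma~\ref{lem:Zariski}(ii) and~(iii), $\Sigma$ is unbounded in $\LL(F)$ for some completion $F$ of $K_0$. By Theorem~\ref{thm:BF}, the inclusion $\Gamma\to\LL(F)$ extends continuously to some $G_i$. But $F$ has characteristic $p$, so $\LL(F)$ is totally disconnected and $O_i$ has compact image. This contradiction shows that $\Sigma$ is finite. Hence each $O_i$ is compact.

\smallskip
\emph{Step 2: the global field and the maps $\phi_i$.}
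For $i\geq 2$, let $G_i$ act on a Cayley--Abels graph of itself or of the given overgroup. This is a connected graph of bounded degree on which $G_i$ acts with compact open vertex stabilisers. Let $V_i$ be one of these and let $C_i$ be the kernel of the action. Only finitely many primes divide the order of the profinite group $V_i/C_i$.

The group $\Delta=\Gamma\cap(G_1\times V_2\times\dots\times V_n)$ is a lattice in $\LL(k)$ commensurated by $\Gamma$. Let $K$, $v$ and $\HH$ be given by the criterion above. Then $\Gamma\subseteq\HH(K)$ by Lemma~\ref{lem:Zariski}(i) and~(ii).

Let $S$ be the set of places at which $\Gamma$ is unbounded. For each $w\in S\setminus\{v\}$, Theorem~\ref{thm:BF} extends the inclusion $\Gamma\to\HH(K_w)$ to a continuous homomorphism $\phi_w\colon G_{i(w)}\to\HH(K_w)$. We have $i(w)\neq 1$. Indeed, $\Delta$ fixes a point in the building of $\HH(K_w)$, so otherwise $G_1$ would preserve a probability measure on that building and have bounded orbits. Set $S_1=\{v\}$ and let $\phi_1$ be the inclusion. For $i\geq 2$, set $S_i=\{w: i(w)=i\}$ and $\phi_i=(\phi_w)_{w\in S_i}$.

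By strong approximation~\cite{Prasad77}, the closure of $\Delta$ in $\prod_{w\neq v}\HH(K_w)$ contains a product $\prod_{w\neq v}Q_w$, where $Q_w$ is the image of a compact open subgroup of $\widetilde\HH(K_w)$. For almost all $w$, we can take the latter to be the hyperspecial subgroup $\widetilde\HH(R_w)$, where $R_w$ is the valuation ring of $K_w$.

\smallskip
\emph{Step 3: $S$ is finite.}
Let $w\in S_i$ with $i\geq 2$. Then $\phi_w(C_i)$ is trivial by Lemma~\ref{lem:Zariski}(iv), and $Q_w\subseteq\phi_w(V_i)$. So the primes dividing the order of $Q_w$ are bounded independently of $w\in S_i$. On the other hand, let $p^{m}$ be the order of the residue field at $w$. For almost all $w$, the order of $\widetilde\HH(R_w)$ is divisible by $p^m-1$, and the kernel of $\widetilde\HH(R_w)\to Q_w$ has bounded order. By Zsigmondy's theorem, $p^m-1$ has a prime factor larger than $m$ once $m>6$. Hence $m$ is bounded on $S_i$, and $S_i$ is finite.

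\smallskip
\emph{Step 4: conclusion.}
For almost all $w$, the group $Q_w$ fixes a unique point of the building, whose stabiliser is $\HH(R_w)$. If such a place $w$ is not in $S$, then the closure of $\Gamma$ in $\HH(K_w)$ is compact and contains $Q_w$, so it lies in $\HH(R_w)$. At the finitely many other places outside $S$, the group $\Gamma$ is bounded. Therefore $\Gamma\cap\HH(\cO_S)$ has finite index in $\Gamma$.

It follows that $\phi=\prod_i\phi_i$ maps $\Gamma$ injectively onto a discrete subgroup of $\HH_S$. The preimage under $\phi$ of a small compact open subgroup is then an open subgroup meeting $\Gamma$ trivially. It has finite Haar measure and is thus compact. Hence $\phi$ is proper, and so is each $\phi_i$.

For $i\geq 2$, the closed group $\phi_i(G_i)$ contains $Q_w$ for all $w\in S_i$. Its intersection with $\HH(K_w)^+$ is thus open in $\HH(K_w)^+$ and normalised by $\Gamma$. By Lemma~\ref{lem:Zariski}(iv) this intersection is unbounded, so it is all of $\HH(K_w)^+$. Consequently the image of $\phi$ contains $\HH_S^+$ and $\phi(\Gamma)$ is a lattice in $\HH_S$. Being virtually contained in the discrete group $\HH(\cO_S)$, it is commensurable with it.
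\end{proof}

\section{Kac--Moody groups}

\subsection{A lemma on generalised Cartan matrices}
Given generalised Cartan matrices $A=(a_{ij})_{i,j\in I}$ and $B=(b_{ij})_{i,j\in J}$, write $B\leq A$ if $J\subseteq I$ and $|b_{ij}|\leq|a_{ij}|$ for all $i,j\in J$. The following observation also underlies the non-linearity theorem of~\cite{Mar19}. We use the notation of~\cite[\S\,4.8]{Kac}.

\begin{lem}\label{lem:Dynkin}
If $A$ is indecomposable and not of finite type, then $B\leq A$ for some $B$ of affine type.
\end{lem}

\begin{proof}
Label each edge $\{i,j\}$ of the diagram by $a_{ij}a_{ji}$. A label $\geq 4$ yields $A_1^{(1)}$ or $A_2^{(2)}$, and a cycle yields $A_l^{(1)}$. Otherwise the diagram is a tree with at least three vertices and labels $\leq 3$.

An edge labelled $3$, together with an adjacent edge whose label is lowered to $1$, yields $G_2^{(1)}$ or $D_4^{(3)}$. Assume that there is no such edge. Two edges labelled $2$ and the path between them yield $C_l^{(1)}$, $A_{2l}^{(2)}$ or $D_{l+1}^{(2)}$. One edge labelled $2$ and a branch vertex yield $B_l^{(1)}$ or $A_{2l-1}^{(2)}$. A path with exactly one edge labelled $2$ which is not of finite type contains $F_4^{(1)}$ or $E_6^{(2)}$. Finally, a simply laced tree not of finite type contains some $D_l^{(1)}$ or $E_l^{(1)}$.
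\end{proof}

\subsection{Complete groups and their quotients}
We recall some facts from~\cite{Rousseau} and~\cite[Chapters~7 and~8]{Mar18}. Let $\cU_A$ be the Tits integral form of the enveloping algebra of the derived Kac--Moody algebra, and $\cU_A^+$ the subring generated by the divided powers $e_i^{(m)}$ of the Chevalley generators. Complete $\cU_A^+\otimes\FF_q$ with respect to height. The group-like elements of this completion form a pro-$p$ group $\widehat U_A$, which is open in $\widehat G_A$.

The group $\widehat U_A$ is topologically generated by the root groups $U_\beta$ of the positive roots, real or imaginary, and $U_\beta$ tends to the identity as the height of $\beta$ tends to infinity. For real $\beta$, it consists of the series $\sum_m a^m e_\beta^{(m)}$ with $a\in\FF_q$. A lift of an element $w$ of the Weyl group $W$ conjugates $U_\beta$ onto $U_{w\beta}$. The real root groups generate $\cG_A$, and the positive ones generate $U_A^+=\cG_A\cap\widehat U_A$.

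A complete Kac--Moody group $G$ of type $A$ has a $BN$-pair with Weyl group $W$ and compact open Borel subgroup. Its building is the positive building of $\cG_A$. We denote by $Z$ the kernel of the action on this building. It is compact, the quotient $G/Z$ is not discrete, and $U_A^+$ embeds in $G/Z$.

The first part of the next lemma is a weak form of the contraction properties established in~\cite{Mar14}.

\begin{lem}\label{lem:normal}
Let $G$ be a complete Kac--Moody group of type $A$.
\begin{itemize}
\item[(i)] A continuous homomorphism from $G$ to a compact or Abelian Hausdorff group is trivial on $\cG_A$. It is trivial on $G$, except possibly when $A$ is affine and $G=\widehat G_A$.
\item[(ii)] A closed normal subgroup of $G$ is contained in $Z$ or is cocompact.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\beta$ be a real root or a positive imaginary root. If the height is bounded above on $W\beta$, then an element $\gamma\in W\beta$ of maximal height is positive and satisfies $\langle\gamma,\alpha_i^\vee\rangle\geq 0$ for all $i$. By~\cite[Theorem~4.3]{Kac}, this forces $A$ to be affine and $\beta$ to be imaginary. In all other cases, every element of $U_\beta$ has conjugates under $\cG_A$ converging to the identity. Such an element dies in any Hausdorff group with closed conjugacy classes. Both assertions follow.

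(ii) Since $W$ is irreducible, a normal subgroup either lies in the Borel subgroup or is transitive on chambers~\cite[IV.2.7, Lemme~2]{Bourbaki}.
\end{proof}

\begin{lem}\label{lem:linear}
Let $G$ be a complete Kac--Moody group of type $A$, let $\HH$ be a simple adjoint group over a local field $k$, and let $\psi\colon G\to\HH(k)$ be a continuous homomorphism with Zariski-dense image which is non-trivial on $\cG_A$.

Then $\ker\psi=Z$ and every open subgroup has Zariski-dense image. Moreover, there is an isotropic simple adjoint group $\LL$ over a local subfield $k'\subseteq k$ such that $G/Z$ is isomorphic to a closed subgroup of $\LL(k')$ containing $\LL(k')^+$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:normal}, the image of $\psi$ is unbounded and its kernel lies in $Z$. Equality follows from Lemma~\ref{lem:Zariski}(iv). If $U<G$ is a compact open subgroup, then $\psi(U)$ is infinite and commensurated by $\psi(G)$, hence Zariski-dense.

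We apply Pink's theorem~\cite[Theorem~0.2]{Pink} to the compact Zariski-dense group $\psi(U)$. It provides a local subfield $k'$, a simple adjoint $k'$-group $\LL$ and an isogeny $\varphi\colon\LL_k\to\HH$ such that $\psi(U)$ lies in $\varphi(\LL(k'))$ and contains the image of an open subgroup of $\widetilde\LL(k')$. As $\LL$ is adjoint, $\varphi$ is bijective on points over an algebraic closure. Set $\psi'=\varphi^{-1}\circ\psi$. By Lemma~\ref{lem:Zariski}(i), $\psi'$ takes its values in $\LL(k')$. It is continuous because $\varphi$ is proper and injective on $\LL(k')$. Its image is unbounded, so it contains $\LL(k')^+$ by Lemma~\ref{lem:Zariski}(iv).

Let $G^+$ be the preimage of $\LL(k')^+$. It is cocompact by Lemma~\ref{lem:normal}(ii), and $G^+/Z\to\LL(k')^+$ is an isomorphism by the open mapping theorem. Thus $\psi'$ is proper, which completes the proof.
\end{proof}

\subsection{Affine type}
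The second assertion below is classical. We include a proof in order to cover the maximal groups, and the twisted types in small characteristic, without identifying them with loop groups.

\begin{lem}\label{lem:affine}
Let $B$ be of affine type.
\begin{itemize}
\item[(i)] There is a continuous representation $\sigma\colon\widehat U_B\to\GL_d(\FF_q(\!(t)\!))$ which is faithful on $U_B^+$, and $U_B^+$ is not virtually soluble.
\item[(ii)] The geometric completion of type $B$ is isomorphic to $\LL(k)^+$ for some isotropic simple adjoint group $\LL$ over a local field $k$ of characteristic $p$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the derived complex Kac--Moody algebra modulo its centre. It is a possibly twisted loop algebra~\cite[Theorems~7.4 and~8.3]{Kac}. Multiplication by a power of the loop variable is therefore an automorphism $\theta$ of the $\cU_B$-module $\mathfrak g$, whose degree is a positive multiple of the null root. Fix a Chevalley generator $e$, with simple root $\alpha$. Choose a translation $w\in W$ with $w\alpha=\alpha+m\deg\theta$ for some $m>0$. Let $w^*$ be a lift of $w$ which is a product of operators $\exp(\pm\ad e_i)$ and $\exp(\pm\ad f_i)$. Real root spaces being one-dimensional, a scalar multiple $t$ of $\theta^m$ satisfies $te=w^*e$.

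Set $M=\cU_B\cdot e\subseteq\mathfrak g$. This group is graded by height, and its homogeneous components are free Abelian of finite rank. Since $w^*$ and its inverse preserve every $\cU_B$-submodule, we have $tM=\cU_B\cdot w^*e=M$. As $t$ has positive degree, $M$ is a free $\ZZ[t,t^{-1}]$-module of finite rank $d$. The space
$$M\otimes_{\ZZ[t,t^{-1}]}\FF_q(\!(t)\!)$$
is the completion of $M\otimes\FF_q$ in the direction of increasing height. The completion of $\cU_B^+\otimes\FF_q$ acts on it continuously and $\FF_q(\!(t)\!)$-linearly. This defines $\sigma$.

The exponential series also define an action of $\cG_B$ on $M\otimes\FF_q$ commuting with $t$. Indeed, the defining relations of $\cG_B$ are identities between Laurent polynomials in the parameters, whose coefficients preserve $M$, and they hold on $\mathfrak g$. The action is non-trivial, since $e\otimes 1\neq 0$ and a lift of $w$ changes its degree. It agrees with $\sigma$ on $U_B^+=\cG_B\cap\widehat U_B$, so it extends to a continuous representation $\bar\sigma$ of $\overline G_B$.

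By Lemma~\ref{lem:normal}(i), $\overline G_B$ has no proper open subgroup of finite index and $\bar\sigma(\overline G_B)$ is not virtually soluble. Lemma~\ref{lem:quotient} thus gives $\psi\colon\overline G_B\to\HH(k)$ with Zariski-dense image and $\ker\bar\sigma\subseteq\ker\psi$. By Lemma~\ref{lem:linear}, $\psi$ maps $U_B^+$ injectively onto a Zariski-dense subgroup, which proves~(i). The same lemma gives~(ii), because $\overline G_B$ has no non-trivial compact quotient.
\end{proof}

\subsection{Linear quotients of open subgroups}\label{sec:parabolic}
Suppose first that $G$ is a quotient of $\overline G_A$ and that the principal submatrix $A_J$ is affine for some $J\subseteq I$. Let $P<G$ be the open subgroup generated by the closure of $U_A^+$ and the groups $U_{-\alpha_j}$ with $j\in J$. It stabilises the standard residue of type $J$, which is the building of $\cG_{A_J}$. The root groups of the positive real roots not supported on $J$ act trivially on this residue, and $P$ induces on it the geometric completion of type $A_J$; compare~\cite[Lemma~4.3]{CM12}. By Lemma~\ref{lem:affine}(ii), we obtain a continuous surjective homomorphism with compact kernel
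\begin{equation}\label{eq:Levi}
\rho\colon P\longrightarrow\LL(k)^+
\end{equation}
which kills $U_{\alpha_i}$ for all $i\notin J$.

\begin{prop}\label{prop:local}
Let $G$ be a complete Kac--Moody group of indefinite type satisfying {\upshape(a)}, {\upshape(b)} or {\upshape(c)}. Then some compact open subgroup has a continuous homomorphism to a simple adjoint group over a local field whose image is Zariski-dense and whose kernel contains a real root group.
\end{prop}

\begin{proof}
Choose an affine matrix $B\leq A$, indexed by $J$, as in Lemma~\ref{lem:Dynkin}. Send $e_j$ to $e_j$ for $j\in J$ and $e_i$ to $0$ for $i\notin J$. This respects the Serre relations and induces a morphism of graded bialgebras $\cU_A^+\to\cU_B^+$, hence a continuous homomorphism
$$\mu\colon\widehat U_A\longrightarrow\widehat U_B.$$
Marquis~\cite[Theorem~A]{Mar19} proves that $\mu$ is surjective when $J=I$. The general case follows since $\widehat U_{A_J}$ is a retract of $\widehat U_A$.

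The kernel of $\mu$ contains a real root group. If $J\neq I$, take $U_{\alpha_i}$ with $i\notin J$. Otherwise $|b_{ij}|<|a_{ij}|$ for some $i\neq j$, because $B\neq A$. The real root $\beta=\alpha_j+|a_{ij}|\alpha_i$ then has root vector proportional to $(\ad e_i)^{|a_{ij}|}e_j$. This vector and its divided powers map to zero by the Serre relations of $B$, so $\mu$ kills $U_\beta$.

Let $\sigma$ be as in Lemma~\ref{lem:affine}. In case~(a), the image of $\sigma\circ\mu$ is not virtually soluble, and Lemma~\ref{lem:quotient} concludes the proof.

In case~(b), we apply that lemma to the restriction of $\sigma\circ\mu$ to the closure of $U_A^+$. The group $\mu(U_A^+)$ contains the simple root groups of $B$, so it suffices to see that they generate a subgroup of $U_B^+$ which is not virtually soluble. If $|J|\geq 3$, then $B$ is $2$-spherical and they generate $U_B^+$ since $q\geq 4$, see~\cite{AM}. If $|J|=2$, they fix the two endpoints of an edge of the negative tree, one each, and their non-trivial elements move that edge. They thus generate their free product, which contains a non-Abelian free group.

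In case~(c), we may assume by~(a) that $G$ is a quotient of $\overline G_A$. We then restrict~\eqref{eq:Levi} to the closure of $U_A^+$, whose image is open in $\LL(k)^+$.
\end{proof}

\section{Proofs of the main results}

\subsection{Dense projections}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $A$ is of indefinite type. By Theorem~\ref{thm:extension}, the homomorphism of Proposition~\ref{prop:local} extends continuously to $G_1$. The kernel of the extension contains a real root group, so it is not contained in $Z$. By Lemma~\ref{lem:normal}(ii) the extension has compact image, and by Lemma~\ref{lem:normal}(i) it is trivial. This contradicts Zariski-density. Hence $A$ is affine.

We claim that $G_1/Z$ is isomorphic to a closed group between $\LL(k)^+$ and $\LL(k)$, for some isotropic simple adjoint group $\LL$ over a local field $k$ of characteristic $p$. For quotients of $\overline G_A$, this is Lemma~\ref{lem:affine}(ii). If $G_1=\widehat G_A$, then Lemmas~\ref{lem:affine}(i) and~\ref{lem:quotient} provide a Zariski-dense homomorphism from an open subgroup $U'<\widehat U_A$ to a simple adjoint group in characteristic $p$, non-trivial on $U_A^+\cap U'$. It extends to $G_1$ by Theorem~\ref{thm:extension}, and Lemma~\ref{lem:linear} proves the claim.

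If $\Gamma$ acts faithfully on the building, it embeds as a lattice in $G_1/Z\times G_2\times\dots\times G_n$ with faithful first projection. When the $G_i$ are compactly generated, Proposition~\ref{prop:arith} shows that it is $S$-arithmetic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
The preceding proof applies to each factor. Thus every $G_i$ is affine, and its quotient $L_i$ by the kernel of its action on the building lies between $\LL_i(k_i)^+$ and $\LL_i(k_i)$. The group $\Gamma$ maps with finite kernel onto a topologically irreducible lattice of $\prod_i L_i$. The kernel of the projection of this lattice to $L_1$ is a discrete normal subgroup of $L_2\times\dots\times L_n$. It meets each of the non-discrete simple groups $\LL_i(k_i)^+$ trivially, hence centralises them, hence is trivial. Now apply Proposition~\ref{prop:arith}.
\end{proof}

\subsection{Faithful projections}\label{sec:faithful}
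Let $G$ be an irreducible CAT(0) group, acting on $X$. We use two results of Caprace and Monod.
\begin{itemize}
\item[\textbf{(N)}] A non-trivial subgroup of $G$ normalised by a lattice acts minimally and without fixed point at infinity, and has trivial centraliser. In particular it is not compact. See~\cite[Theorem~2.4]{CM09b} and~\cite[Theorem~1.10]{CM09a}.
\item[\textbf{(C)}] If a subgroup of $G$ acts minimally and without fixed point at infinity, then each of its commensurated subgroups fixes a point of $X$ or acts minimally. See~\cite[Proposition~4]{CM19}.
\end{itemize}

\begin{lem}\label{lem:SIN}
Let $G$ be an irreducible CAT(0) group and $V$ a profinite group. Let $\Sigma<G\times V$ be a non-discrete subgroup which projects faithfully to $G$ and contains a finitely generated lattice of $G\times V$. Then $\overline\Sigma\cap G\neq 1$.
\end{lem}

\begin{proof}
The lattice and a compact open subgroup of $\overline\Sigma$ generate an open subgroup of finite covolume, hence of finite index. Thus $\overline\Sigma$ is compactly generated. If it met $G$ trivially, it would inject continuously into $V$ and be residually discrete. It would then have a compact open normal subgroup by~\cite[Corollary~4.1]{CM11}. This subgroup projects trivially to $G$ by~(N), yet it contains non-trivial elements of $\Sigma$.
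\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faithful}]
Let $J$, $P$ and $\rho\colon P\to\LL(k)^+$ be as in \S\,\ref{sec:parabolic}. Write $G'=G_3\times\dots\times G_n$ and choose compact open subgroups $U<P$, $V<G_2$ and $V'<G'$. Set
\begin{align*}
\Pi&=\Gamma\cap(P\times G_2\times V'), & \Lambda&=\Gamma\cap(U\times G_2\times G'),\\
\Delta&=\Gamma\cap(P\times V\times V'), & \Gamma_2&=\Gamma\cap(U\times G_2\times V').
\end{align*}
The group $\Gamma_2$ is commensurated by $\Gamma$ and projects to a lattice of $G_2$. It is finitely generated, since $\Gamma$ is uniform or $G_2$ has property~(T). The groups $\Delta$, $\Gamma_2$ and $\Gamma\cap(U\times V\times G')$ are infinite, being lattices in non-compact groups. Hence neither the image of $\Pi$ in $G_2\times V'$ nor that of $\Lambda$ in $U\times G_2$ is discrete. Let $N$ and $N'$ be the respective intersections of their closures with $G_2$. Both are non-trivial by Lemma~\ref{lem:SIN}.

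Since $U$ is open, $N'$ is also the intersection of $G_2$ with the closure of $\Gamma$ in $G_1\times G_2$. It is therefore normalised by $\pr_2(\Gamma)$. In the same way, $N$ is normalised by the projection of $\Gamma\cap(P\times G_2\times G')$. As $N$ is closed and $N'$ lies in the closure of $\pr_2(\Lambda)$, the group $N'$ normalises $N$.

\smallskip
\emph{Step 1: $\Pi$ is arithmetic.}
Let $M$ be the kernel of $\rho\circ\pr_1$ on $\Pi$. Since $\ker\rho$ is compact, $M$ is a discrete normal subgroup of the closure of $\Pi$ in $G_2\times V'$. It meets $N$ trivially, because $\Gamma$ projects faithfully to $G'$. Hence $\pr_2(M)$ centralises $N$, and $M$ is trivial by~(N).

Thus $\Pi$ embeds in $\LL(k)^+$. Its image contains a lattice, the image of $\Delta$, and an infinite bounded group, the image of $\Gamma_2$. A non-discrete closed subgroup of finite covolume in $\LL(k)^+$ is the whole group (\cite{Prasad77}, \cite[II.5.1]{Margulis}), so this image is dense. Let $T$ be the closure of $\pr_2(\Pi)$. By Proposition~\ref{prop:arith}, the lattice $\Pi<\LL(k)^+\times T$ is $S$-arithmetic. Let $K$, $\HH$, $S_1=\{v\}$ and $S_2$ be the corresponding data.

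By~(N), the non-compact group $T$ has no non-trivial compact normal subgroup and no two commuting non-trivial normal subgroups. So $S_2$ is a single place $w$, and we may identify $T$ with a subgroup of $\HH(K_w)$ containing the simple group $T^+=\HH(K_w)^+$. Under this identification, $\pr_2(\Delta)$ is commensurable with $\HH(\cO_{\{v\}})$ and $\pr_2(\Gamma_2)$ is a Zariski-dense subgroup of $\HH(K)$.

\smallskip
\emph{Step 2: $\pr_2(\Gamma)$ normalises $T^+$.}
By~(N), the centraliser of $T^+$ in $G_2$ is trivial. The non-trivial normal subgroup $N$ of $T$ therefore contains $T^+$, whence $T^+=[N,N]$. It follows that $N'$ and $T^+$ normalise each other. They do not commute, so $T^+$ is a normal subgroup of $N'$. Any conjugate of $T^+$ under $\pr_2(\Gamma)$ is again a simple normal subgroup of $N'$. It cannot commute with $T^+$, so it equals $T^+$.

\smallskip
\emph{Step 3: $J=I$.}
The group $\Gamma^+=\Gamma\cap\pr_2^{-1}(T^+)$ is normal in $\Gamma$ and contains $[\Pi,\Pi]\neq 1$. Its image in $\HH(K_w)$ commensurates $\pr_2(\Gamma_2)$, so it lies in $\HH(K)$ by Lemma~\ref{lem:Zariski}(i). This image therefore commensurates $\HH(\cO_{\{v\}})$. Since $\pr_2$ is faithful, $\Gamma^+$ commensurates $\Delta$.

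We now work in $G_1$, which acts on a minimal invariant convex subspace $X_1$ of the CAT(0) realisation of its building. By~(N), the group $\Gamma^+\Delta$ acts on $X_1$ minimally and without fixed point at infinity. The group $\Delta$ has unbounded orbits, so it acts minimally by~(C). But $\Delta$ stabilises the standard residue of type $J$, which is convex. The distance to this residue is a convex $\Delta$-invariant function, hence constant on $X_1$. As $X_1$ is cobounded in the building, $W_J$ has finite index in $W$. In an infinite irreducible Coxeter group, this forces $J=I$.

\smallskip
Thus $A$ is affine and $G_1=P\cong\LL(k)^+$. By Step~1, $\Gamma$ projects densely to $G_1$. It remains to apply Proposition~\ref{prop:arith} to $\Gamma$ in the product of the closures of its projections.
\end{proof}

\begin{remark}\label{rem:CM}
Uniformity or property~(T) served only to make $\Gamma_2$ finitely generated. We do not know how to dispense with this. The difficulty is that faithfulness on $G_1$ does not formally imply faithfulness on the residue, since $\ker\rho$ is an infinite compact group. One would like to invoke~\cite[Proposition~2.4]{CM12}, according to which a residually finite, algebraically irreducible CAT(0) lattice has faithful projections. That statement, however, needs a finiteness hypothesis. The infinitely generated lattice constructed just before it in~\cite{CM12} is algebraically irreducible and has a non-faithful projection. It is also residually finite: each non-trivial element survives in a retract obtained by keeping finitely many coordinates, and these retracts are virtually products of two free groups. For this reason we have used neither that proposition nor the main theorems of~\cite{CM12}.
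\end{remark}

\end{document}
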